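\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ai}{\operatorname{Ai}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Soliton Resolution and the Law of Cherenkov Friction for a Tracer Particle in a Bose Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We consider the Hamiltonian equations for a heavy tracer particle in a three-dimensional Bose--Einstein condensate, in the Bogolubov limit. We prove that, for every coupling strength and every initial state of finite energy, the velocity of the particle converges to a limit that does not exceed the speed of sound. The field splits, in the energy norm, into a traveling wave and a free sound wave. The interaction potential need not be symmetric or have mean zero. At weak coupling we also determine the exact range of the friction law that Fr\"ohlich and Gang established for potentials $(-\Delta)^nV$ with $n\ge\frac34$: it holds for $n>\frac14$ and fails for $0\le n\le\frac14$.

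\tableofcontents

\section{Physical Background and Equations of Motion}

A particle crossing a Bose--Einstein condensate faster than sound radiates sound waves and is slowed down. Landau's criterion suggests that it eventually moves uniformly, at the speed of sound or below, whatever its initial state. We prove this for the mean-field model studied in \cite{EFGSS,FG,FG2}. In units where the mass of the particle and the speed of sound equal $1$, the equations of motion are
\begin{align}
\dot X_t&=P_t,\qquad \dot P_t=-\sqrt\rho\int(\nabla W)(X_t-x)\Re\beta_t(x)\,dx,\label{eq:P}\\
i\dot\beta_t&=-\Delta\beta_t+\Re\beta_t+\sqrt\rho\,W(X_t-\cdot).\label{eq:beta}
\end{align}
Here $X_t,P_t\in\R^3$ are the position and momentum of the particle, and $\beta_t$ is the deviation of the order parameter from its ground-state value. The constant $\rho>0$, called $\rho_0$ in \cite{FG}, measures the coupling. The energy
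\[
H=\tfrac12|P|^2+\|\beta\|_E^2+\sqrt\rho\int W(X-x)\Re\beta\,dx,\qquad
\|\beta\|_E^2:=\tfrac12\int|\nabla\beta|^2+(\Re\beta)^2,
\]
is conserved. We say that $\beta$ has finite energy if $\beta\in L^6$ and $\|\beta\|_E<\infty$. For each $|v|\le1$ there is a traveling wave $P_t=v$, $\beta_t=\beta^v(\cdot-X_t)$.

The earlier results on the long-time behavior of this system that we know of are perturbative. Stability of subsonic motion is proven in \cite{EFGSS,FG2}. The supersonic case is due to Fr\"ohlich and Gang \cite{FG}. They take $W=(-\Delta)^nV$ with $n\ge\frac34$, where $V$ is smooth, spherically symmetric and exponentially decaying, $\hat V(0)\ne0$, and $\hat V$ vanishes only on a discrete set of spheres. They assume that $\rho$ is small, that $\beta_0$ is small and exponentially localized, and that $\frac{11}{10}\le|P_0|\le10$. They show that $P_t$ obeys an effective equation with a friction force and tends to a unit vector. L\'eger \cite{L} proved convergence for arbitrary $P_0$, but in dimension five, for small coupling and small $\beta_0$, and with $n>\frac14$. (He remarks that $n>0$ suffices.)

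Results for arbitrary data are known in a related model, in which the field obeys the wave equation and the particle is relativistic; see Komech and Spohn \cite{KS} and, for scattering in the energy norm, \cite{IKS}. There the particle is always slower than the waves, and all waves have the same speed. Neither is true of \eqref{eq:P}--\eqref{eq:beta}.

In this paper we remove all smallness assumptions in three dimensions and allow every $n\ge0$. This includes the generic case $\int W\neq0$. We also find the exact range of $n$ in which the effective equation of \cite{FG} is valid.

Section \ref{sec:main} contains the results and reduces the main one to two propositions. Theorems \ref{thm:main} and \ref{thm:weak} are proven in Sections \ref{sec:pf1} and \ref{sec:pf2}, the two propositions in Sections \ref{sec:landau} and \ref{sec:rigid}, and Theorem \ref{thm:sharp} in Section \ref{sec:sharp}. Three estimates of oscillatory integrals are deferred to the appendices.

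\textit{Notations}: We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ for $a\lesssim b\lesssim a$. The Fourier transform on $\R^3$ is unitary; on $\R$ we use $\hat b(\xi)=\int b(r)e^{-i\xi r}dr$. We set
\[
\om(k):=|k|\sqrt{1+|k|^2},\qquad \lambda(\xi):=\xi\sqrt{1+\xi^2},\qquad \Omega_v(k):=\om(k)-k\cdot v,
\]
and
\[
I[m](t,x):=\int_{\R^3}e^{i(\om(k)t-k\cdot x)}m(k)\,dk .
\]

\section{Statement of the Results and Strategy of Proof}\label{sec:main}

We assume (A) throughout, and (B) where stated.
\begin{itemize}
\item[(A)] $W=(-\Delta)^nV$, where $n\ge0$ and $V$ is a real Schwartz function with $\hat V(0)\ne0$.
\item[(B)] $\hat V(k)\ne0$ for all sufficiently large $|k|$.
\end{itemize}
Condition (B) is a weak form of the Wiener condition of \cite{KS}. A Gaussian $W$ satisfies both conditions, with $n=0$.

\begin{theorem}\label{thm:main}
Assume (A) and (B), and let $\rho>0$ be arbitrary. Every finite-energy solution of \eqref{eq:P}--\eqref{eq:beta} has the following properties, as $t\to\infty$.
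\begin{itemize}
\item[(1)] $P_t$ converges to a vector $P_\infty$ with $|P_\infty|\le1$.
\item[(2)] There is a finite-energy solution $\beta^+$ of the free equation $i\dot\beta^+=-\Delta\beta^++\Re\beta^+$ such that
\[
\|\beta_t-\beta^{P_\infty}(\cdot-X_t)-\beta^+_t\|_E\to0 .
\]
If $\Delta\beta_0\in L^2$, then also $\|\beta_t-\beta^{P_\infty}(\cdot-X_t)\|_\infty\to0$.
\end{itemize}
\end{theorem}

The traveling waves show that every $P_\infty$ in the closed unit ball occurs.

The friction force on a particle of velocity $v$ is $-\rho F(v)$, where
\begin{equation}\label{eq:F}
F(v):=2\pi\int k\,w(k)\,\delta(\Omega_v(k))\,dk,\qquad w(k):=\frac{|k|^2|\hat W(k)|^2}{2\om(k)} .
\end{equation}
It vanishes for $|v|\le1$ and has size $\rho(|v|-1)^{2n+2}$ for bounded $|v|>1$. For spherically symmetric $V$ it is the term $D_1$ of \cite{FG}.

\begin{theorem}\label{thm:weak}
Assume (A) with $n>\frac14$. Let $|P_0|>1$, $\nabla\beta_0\in L^2$, and $(1+|x|)^N\beta_0\in L^2$ for all $N$. If $\rho$ is small enough, then
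\begin{align}
|P_t|-1&\asymp(1+\rho t)^{-\frac1{2n+1}}&&\text{for }t\ge0,\label{eq:rate}\\
|\dot P_t+\rho F(P_t)|&\lesssim\rho^{\frac14}\cdot\rho|F(P_t)|&&\text{for }t\ge\rho^{-\frac12}.\label{eq:law}
\end{align}
Statements (1) and (2) of Theorem \ref{thm:main} hold, with $|P_\infty|=1$. The constants and the threshold for $\rho$ are uniform for $|P_0|$ in compact subsets of $(1,\infty)$ and for $\beta_0$ bounded in the above norms.
\end{theorem}

This theorem needs neither (B), nor symmetry of $V$, nor smallness of $\beta_0$. (The remainder bound of \cite{FG} has the larger factor $\rho^{1/10}$ and starts at the earlier time $\rho^{-1/10}$.) The next result shows that the condition $n>\frac14$ is optimal, and that (B) cannot be replaced in Theorem \ref{thm:main} by the Fermi-Golden-Rule condition of \cite{FG}.

\begin{theorem}\label{thm:sharp}
\begin{itemize}
\item[(a)] Let $0\le n\le\frac14$, let $V$ be spherically symmetric, and let $\rho>0$. No solution with $\beta_0=0$ satisfies $|P_t|>1$ and $|\dot P_t+\rho F(P_t)|\le\frac12\rho|F(P_t)|$ for all large $t$.
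\item[(b)] For every $n\ge0$ there are $\rho>0$ and a spherically symmetric, exponentially decaying $V$ satisfying (A), with $\hat V$ vanishing only on a discrete set of spheres, for which some finite-energy solution describes uniform circular motion.
\end{itemize}
\end{theorem}

\begin{remark}
Theorem \ref{thm:main} gives no rate of convergence. Outside the setting of Theorem \ref{thm:weak}, we do not determine whether an initially supersonic particle ends at the speed of sound or strictly below it.
\end{remark}

We now diagonalize the field equation. Set
\[
a:=\frac1{\sqrt2}\Big(\frac{\om^{1/2}}{|k|}\,\widehat{\Re\beta}+i\frac{|k|}{\om^{1/2}}\,\widehat{\Im\beta}\Big),\qquad
c:=\sqrt{\frac\rho2}\,\frac{|k|}{\om^{1/2}}\,\overline{\hat W}.
\]
The map $\beta\mapsto a$ is a real-linear isometry from the energy space onto $\E:=L^2(\R^3,\om\,dk)$, whose norm we denote by $\|\cdot\|$. We have $|c|^2=\rho w\asymp|k|^{4n+1}$ near $k=0$. The equations of motion become
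\begin{equation}\label{eq:a}
i\dot a_t=\om a_t+c\,e^{-ik\cdot X_t},\qquad \dot P_t=2\Im\int k\,\bar c\,e^{ik\cdot X_t}a_t\,dk .
\end{equation}
They are solved locally by contraction (cf.\ \cite{EFGSS}), and they conserve
\[
H=\tfrac12|P|^2+\|a\|^2+2\Re\int\bar c\,e^{ik\cdot X}a\,dk,\qquad \Pi:=P+\int k|a|^2dk .
\]
Since $\int(1+|k|^2)|c|^2\om^{-1}dk<\infty$, solutions are global, and $\|a_t\|$, $|P_t|$ and $|\dot P_t|$ are bounded. We fix $\nu\ge2$ with $|P_t|\le\nu$.

The profile $\beta^v$ corresponds to $S_v:=-c/\Omega_v$. It lies in $\E$ also for $|v|=1$. Indeed, in that case $\Omega_v\asymp|k|(|k|^2+\theta^2)$ near $k=0$, where $\theta$ is the angle between $k$ and $v$.

We call $m$ a \emph{symbol of order $\ell$} if $|\partial^\alpha m|\lesssim|k|^{\ell-|\alpha|}(1+|k|)^{-N}$ on $\R^3\setminus0$, for all $\alpha$ and $N$.

\begin{lemma}\label{lem:disp}
(a) Let $m$ be supported in $\kappa/2\le|k|\le2\kappa$, with $|\partial^\alpha m|\lesssim\kappa^{-|\alpha|}$. If $\kappa\le1$, then
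\begin{equation}\label{eq:dyadic}
|I[m](t,x)|\lesssim\kappa^3(1+\kappa|t|)^{-1}(1+\kappa^3|t|)^{-\frac12}.
\end{equation}
For $\kappa>1$ this holds with a constant growing polynomially in $\kappa$.

(b) If $m$ is a symbol of order $\ell\ge0$, and $|x|\le(1+q)|t|$ with $q\ge0$, then
\begin{equation}\label{eq:symbol}
|I[m](t,x)|\lesssim(1+|t|)^{-\frac{\ell+5}3}+(1+|t|)^{-\frac32}\min(q,1)^{\frac{2\ell+1}4}.
\end{equation}
In particular, $\sup_x|I[m](t,x)|\lesssim(1+|t|)^{-3/2}$.
\end{lemma}

This is proven in Appendix \ref{app:disp}. The amplitude
\[
A_t:=e^{i\om t}a_t=a_0-ic\int_0^te^{i(\om s-k\cdot X_s)}ds
\]
is bounded in $\E$. By the lemma, $\int A_t\psi\,dk$ converges for every $\psi\in C_c^\infty(\R^3\setminus0)$. Hence $A_t$ converges weakly in $\E$ to some $A_\infty$. On the set $U:=\{k\neq0:\hat V(k)\ne0\}$ put $J:=i(A_\infty-a_0)/c$. Then $\int\om|c|^2|J|^2dk<\infty$, and for $\psi\in C_c^\infty(U)$ and $u\ge0$,
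\begin{equation}\label{eq:J}
\int_0^\infty I[\psi](s-u,X_s-X_u)\,ds=\int J\psi\,e^{-i(\om u-k\cdot X_u)}dk .
\end{equation}
This identity expresses the finiteness of the radiated energy. We extract two consequences from it. The first is a quantitative Landau criterion, valid at any coupling.

\begin{proposition}\label{prop:landau}
Assume (A). For every finite-energy solution and every $\sigma<\frac1{2n+2}$ there is a constant $C$ such that
\begin{equation}\label{eq:landau}
|X_t-X_s|\le(t-s)+C(1+t-s)^{1-\sigma}\qquad(0\le s\le t).
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:rigid}
Assume (A) and (B). For every finite-energy solution there are times $t_j\to\infty$ and a vector $v$ with $|v|\le1$ such that
\begin{equation}\label{eq:lin}
X_{t_j+s}-X_{t_j}\to sv\quad\text{locally uniformly in }s\in\R .
\end{equation}
\end{proposition}

Theorem \ref{thm:main} follows from these in two steps. We first pair the field emitted before time $t$ with the field emitted after it. This ``double Duhamel'' argument needs decay faster than $t^{-2}$, which is one reason for the choice of dimension five in \cite[\S1.3]{L}. Proposition \ref{prop:landau} supplies this decay along the trajectory in dimension three. We then use the conserved quantity $H-v\cdot\Pi$ to pass from one sequence of times to all times. This use of $H-v\cdot\Pi$ is the orbital stability idea of \cite{KS}.

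To prove Proposition \ref{prop:landau}, we insert into \eqref{eq:J} a wave that is essentially positive along supersonic curves. To prove Proposition \ref{prop:rigid}, we observe that limits of the trajectory do not radiate. This forces every entire function of their transverse coordinate $Y_1+iY_2$ to have a mean-value property. Complex null directions enter here, as they do in Calder\'on's inverse problem \cite{C}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:pf1}

Write
\begin{equation}\label{eq:split}
a_t=e^{-i\om t}A_\infty+e^{-ik\cdot X_t}r_t,\qquad r_t:=e^{-i(\om t-k\cdot X_t)}(A_t-A_\infty).
\end{equation}

\begin{lemma}\label{lem:strong}
Assume (A). If \eqref{eq:lin} holds for some $t_j\to\infty$ and $|v|\le1$, then $r_{t_j}\to S_v$ in $\E$.
\end{lemma}

\begin{proof}
For $\psi\in C_c^\infty(\R^3\setminus0)$, dominated convergence gives
\[
\int r_{t_j}\psi\,dk=i\int_0^\infty I[c\psi](s,X_{t_j+s}-X_{t_j})\,ds\to i\int_0^\infty I[c\psi](s,sv)\,ds=\int S_v\psi\,dk .
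\]
So $r_{t_j}\to S_v$ weakly, and it remains to show that the norms converge.

Let $K:=I[\om|c|^2]$; the symbol has order $4n+2$. Since $(2n+\frac54)/(2n+2)\ge\frac58$, we can choose $\sigma$ in \eqref{eq:landau} with $\sigma(2n+\frac54)\ge\frac35$. Then \eqref{eq:symbol}, with $q=C\tau^{-\sigma}$, yields
\begin{equation}\label{eq:K}
|K(\tau,X_{s+\tau}-X_s)|\lesssim(1+\tau)^{-2-\frac1{10}}\qquad(s,\tau\ge0).
\end{equation}
Because $A_t-A_\infty\to0$ weakly,
\begin{align*}
\|r_t\|^2&=\Re\langle A_t-a_0,\,A_t-A_\infty\rangle_\E+o(1)\\
&=-\Re\int_0^t\!\!\int_0^\infty K(s+s',X_{t+s'}-X_{t-s})\,ds'\,ds+o(1).
\end{align*}
By \eqref{eq:K} and dominated convergence, along $t_j$ this tends to
\[
-\Re\int_0^\infty\tau K(\tau,\tau v)\,d\tau=-\lim_{\ep\downarrow0}\Re\int\frac{\om|c|^2}{(\ep-i\Omega_v)^2}\,dk=\|S_v\|^2 .\qedhere
\]
\end{proof}

Now take $t_j$ and $v$ from Proposition \ref{prop:rigid}. Since $\dot P$ is bounded, $P_{t_j}\to v$. Up to an additive constant,
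\[
H-v\cdot\Pi=\tfrac12|P_t-v|^2+\int\Omega_v\,|e^{ik\cdot X_t}a_t-S_v|^2dk ,
\]
and $0\le\Omega_v\le2\om$. We insert \eqref{eq:split} and expand the square. The term quadratic in $A_\infty$ is constant. The cross term pairs $A_\infty$ with $A_t-A_\infty-e^{i(\om t-k\cdot X_t)}S_v$. This tends weakly to zero, by Lemma \ref{lem:disp} and density. Consequently
\[
\tfrac12|P_t-v|^2+\int\Omega_v|r_t-S_v|^2dk
\]
has a limit as $t\to\infty$. By Lemma \ref{lem:strong} it tends to zero along $t_j$. Hence $P_t\to v$, which is Statement (1).

It follows that \eqref{eq:lin} holds along every sequence $t_j\to\infty$. By Lemma \ref{lem:strong}, $r_t\to S_v$ in $\E$. This is the first part of Statement (2), with $\beta^+_t$ corresponding to $e^{-i\om t}A_\infty$.

For the second part, split $\beta_t-\beta^v(\cdot-X_t)$ with a smooth frequency cutoff at $|k|\sim R$. On the low frequencies the energy norm controls the $L^\infty$-norm. Also, the low-frequency part of $\beta_t^+$ tends to zero in $L^\infty$, by Lemma \ref{lem:disp} and density.

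The high-frequency part is small as $R\to\infty$, uniformly in $t$. For $\beta^v$ and for the free evolution of $\beta_0$, this holds because their Fourier transforms are integrable at infinity. For the Duhamel term it follows from the integrable bound in Lemma \ref{lem:disp}(b), whose constant tends to zero with the tail of $\hat V$. \qed

\section{The Friction Law -- Proof of Theorem \ref{thm:weak}}\label{sec:pf2}

We may take $X_0=0$. Eliminating the field from \eqref{eq:a} gives
\begin{equation}\label{eq:eff}
\dot P_t=f(t)-\rho\int_0^t\Gamma(\tau,X_t-X_{t-\tau})\,d\tau,
\end{equation}
where
\[
\Gamma:=2\Re I[kw],\qquad f(t):=-2\Im I[kc\,\bar a_0](t,X_t).
\]
The function $kc\,\bar a_0$ is $\sqrt\rho$ times a symbol of order $2n+1$. For $|x|\le(1+q)\tau$ and $j\ge0$, \eqref{eq:symbol} gives
\begin{equation}\label{eq:Gamma}
|\nabla_x^j\Gamma(\tau,x)|\lesssim(1+\tau)^{-\frac{4n+7+j}3}+(1+\tau)^{-\frac32}\min(q,1)^{2n+\frac54+\frac j2}.
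\end{equation}
Abel summation shows that $\int_0^\infty\Gamma(\tau,\tau v)\,d\tau=F(v)$. For $|v|>1$, polar coordinates give
\[
v\cdot F(v)=\frac\pi{|v|}\int_0^{\sqrt{|v|^2-1}}r^3\int_0^{2\pi}|\hat W|^2\,d\alpha\,dr ,
\]
where $\alpha$ parametrizes the circle $|k|=r$, $k\cdot v=\om(k)$. Moreover $|F(v)|\le v\cdot F(v)$, because $|k|\le\om$. Since $\hat V(0)\ne0$, we conclude that
\begin{equation}\label{eq:Fsize}
|F(v)|\asymp v\cdot F(v)\asymp(|v|-1)^{2n+2}\qquad\text{for bounded }|v|>1 .
\end{equation}

Put $t_0:=\rho^{-1/2}$ and $Q(t):=(1+\rho t)^{-1/(2n+1)}$. By \eqref{eq:eff} and Lemma \ref{lem:disp}, $|\dot P_t|\lesssim\rho+\sqrt\rho\,(1+t)^{-3/2}$. Hence $|P_t-P_0|\lesssim\sqrt\rho$ on $[0,t_0]$, and $|\dot P_t|\lesssim\rho$ on $[t_0/2,t_0]$.

Let $T\ge t_0$, and suppose that
\begin{equation}\label{eq:boot}
|P_t|>1,\qquad|\dot P_t+\rho F(P_t)|\le\frac{\rho\,P_t\cdot F(P_t)}{2|P_t|}\qquad\text{for }t_0\le t<T .
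\end{equation}
Then $-\frac d{dt}|P_t|\asymp\rho(|P_t|-1)^{2n+2}$ on this interval. Therefore, with constants independent of $\rho$ and $T$,
\begin{equation}\label{eq:cons}
|P_t|-1\asymp Q(t)\ \text{ on }[0,T],\qquad|\dot P_t|\lesssim\rho\,Q(t)^{2n+2}\ \text{ on }[t_0/2,T].
\end{equation}

Fix $t\in[t_0,T]$ and write $Q=Q(t)$. The mean of $Q(\cdot)$ over any interval $[t-\tau,t]\subset[0,t]$ is $O(Q)$. Thus $X_t-X_{t-\tau}$ and $\tau P_t$ both lie in the ball of radius $(1+CQ)\tau$. Set $\tau_0:=\frac14\rho^{-1/2}Q^{-3/2}$. Since $Q^{-3/2}\le1+\rho t$, we have $\tau_0\le t/2$. We compare \eqref{eq:eff} with $-\rho F(P_t)$ in three steps.

The times $\tau\ge\tau_0$ contribute to each of the two integrals of $\Gamma$ at most a constant times
\[
\tau_0^{-\frac{4n+4}3}+\tau_0^{-\frac12}Q^{2n+\frac54}\lesssim\rho^{\frac14}Q^{2n+2}.
\]
For $\tau\le\tau_0$ we have $|X_t-X_{t-\tau}-\tau P_t|\lesssim\tau^2\rho\,Q^{2n+2}$. By \eqref{eq:Gamma}, the two integrals over $[0,\tau_0]$ differ by at most a constant times
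\[
\rho\,Q^{2n+2}\Big(\int_0^\infty\tau^2(1+\tau)^{-\frac{4n+8}3}d\tau+\tau_0^{\frac32}Q^{2n+\frac74}\Big)\lesssim\rho^{\frac14}Q^{2n+2}.
\]
The integral in the bracket converges precisely because $n>\frac14$. Finally, $t^{-2/3}\lesssim Q$, so \eqref{eq:symbol} gives $|f(t)|\lesssim\sqrt\rho\,t^{-3/2}Q^{n+3/4}$. As $Q^{-n-5/4}\le1+\rho t$,
\[
\frac{|f(t)|}{\rho\,Q^{2n+2}}\lesssim\rho^{-\frac12}t^{-\frac32}(1+\rho t)\lesssim\rho^{\frac14}.
\]

We have shown \eqref{eq:law} on $[t_0,T]$. For small $\rho$ it is strictly stronger than the inequality in \eqref{eq:boot}. Since \eqref{eq:boot} is vacuous for $T=t_0$, continuity shows that it holds with $T=\infty$. This proves \eqref{eq:rate} and \eqref{eq:law}.

By \eqref{eq:cons}, $\dot P$ is integrable, so $P_t$ converges to a unit vector. The proof of Statement (2) in Section \ref{sec:pf1} used only (A) and the convergence of $P_t$, so it applies here. \qed

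\section{Proof of Proposition \ref{prop:landau}}\label{sec:landau}

We first show that the particle can outrun sound only from a small set of times. For $M\ge64$ and small $\delta>0$, let
\[
G_\delta:=\big\{u\ge0:\ |X_{u+t}-X_u|\ge(1+\delta^2)t-\delta^{-1}\ \text{ for all }0\le t\le M\delta^{-3}\big\}.
\]

\begin{lemma}\label{lem:G}
There is an $M$, depending only on $\nu$, such that for every $\ep>0$ the Lebesgue measure of $G_\delta$ satisfies $|G_\delta|\lesssim\delta^{-4n-4-\ep}$ for all small $\delta$.
\end{lemma}

\subsection{A test wave and the proof of Lemma \ref{lem:G}}

Let $\vartheta$ be smooth and nondecreasing, with $\vartheta=0$ on $(-\infty,1]$ and $\vartheta=1$ on $[2,\infty)$. Put $\mu:=M^{-1/3}\delta$ and
\[
b(r):=\vartheta(\delta r)-\vartheta(\mu r).
\]
Then $b\ge0$, $b(r)=0$ for $r\le1/\delta$, and $b=1$ on $[2/\delta,1/\mu]$. Define
\[
b_t(r):=\frac1{2\pi}\int e^{i(\xi r+\lambda(\xi)t)}\hat b(\xi)\,d\xi,\qquad
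\varphi(t,x):=\frac{b_t(|x|)-b_t(-|x|)}{|x|}.
\]
In polar coordinates one checks that $\varphi=\Re I[\psi]$, with $\psi(k)=i\hat b(|k|)/(2\pi^2|k|)$.

Decompose $\psi=\sum_\kappa\psi_\kappa$ dyadically. We have $i\xi\hat b(\xi)=\widehat{\vartheta'}(\xi/\delta)-\widehat{\vartheta'}(\xi/\mu)$. So, for any $N$ and uniformly in $\delta$ and $\mu$,
\begin{equation}\label{eq:psi}
|\partial^\alpha\psi_\kappa|\lesssim m_\kappa\,\kappa^{-2-|\alpha|},\qquad m_\kappa:=\min\{\kappa/\mu,\,1,\,(\delta/\kappa)^N\}.
\end{equation}

The wave $\varphi$ is a positive spherical shell that contracts to a point and re-emerges with negative sign. A particle leaving that point supersonically escapes the negative shell. The following lemma, proven in Appendix \ref{app:wave}, makes this precise.

\begin{lemma}\label{lem:wave}
If $\delta^2M^{1/3}\le1$ and $u\in G_\delta$, then
\[
\int_0^\infty\varphi(s-u,X_s-X_u)\,ds\ge\frac{\log M}{3\nu}-C ,
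\]
where $C$ depends only on $\nu$.
\end{lemma}

Fix $M$ so that the right side is at least $2$, and let $\ep\in(0,1)$. Set
\[
\Phi_\kappa(u):=\int_0^\infty I[\psi_\kappa](s-u,X_s-X_u)\,ds .
\]
By \eqref{eq:dyadic} and \eqref{eq:psi}, $|\Phi_\kappa|\lesssim m_\kappa\log(2/\kappa)$ for $\kappa\le1$, and $|\Phi_\kappa|\lesssim m_\kappa\kappa^C$ for $\kappa>1$. Thus the scales $\kappa\notin[\delta^{1+\ep},\delta^{1-\ep}]$ contribute $o(1)$ as $\delta\to0$, uniformly in $u$. On $G_\delta$, the remaining $O(\log\frac1\delta)$ terms therefore satisfy $\sum|\Phi_\kappa|\ge1$.

For these $\kappa$, the function $\Phi_\kappa$ is given by \eqref{eq:J}. Since $\om|c|^2\asymp|k|^{4n+2}$ near zero, $\|J\psi_\kappa\|_2^2\lesssim\kappa^{-4n-6}$. Let $\chi_\kappa$ be a real cutoff at scale $\kappa$ that equals $1$ on the support of $\psi_\kappa$. Consider the operator $T:L^2(\R^3)\to L^2(0,\infty)$,
\[
(Tg)(u):=\int g\chi_\kappa\,e^{-i(\om u-k\cdot X_u)}dk .
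\]
The kernel of $TT^*$ is $I[\chi_\kappa^2](u'-u,X_{u'}-X_u)$. By \eqref{eq:dyadic} and Schur's test, $\|T\|^2\lesssim\kappa^2\log\frac1\kappa$. Hence
\[
\int_0^\infty|\Phi_\kappa(u)|^2du\lesssim\kappa^{-4n-4}\log\tfrac1\kappa .
\]
Chebyshev's inequality gives $|G_\delta|\lesssim\delta^{-(1+\ep)(4n+4)}\log^3\frac1\delta$. Since $\ep$ is arbitrary, Lemma \ref{lem:G} follows. \qed

\subsection{Induction on scales}

For $I=[s,t]$, call $L(I):=|X_t-X_s|-(t-s)$ the \emph{lead} gained on $I$. Fix $\ep>0$, and fix $\delta_0$ so small that Lemma \ref{lem:G} applies for $\delta\le\delta_0$. Choose $\Lambda\ge8M$ with $\Lambda^2\delta_0^2\ge\nu$. Put $\delta_j:=\Lambda^{-j}\delta_0$ for $j\in\mathbb Z$, and $B:=8M\Lambda^2$.

Let $\mathcal F_j$ be the set of intervals $I\subset[0,\infty)$ with
\[
L(I)\ge2\delta_j^2|I|\quad\text{and}\quad L(I)\ge B/\delta_j .
\]
Let $D_j$ be the supremum of $\sum L(I)$ over finite non-overlapping families in $\mathcal F_j$. For $j<0$ the set $\mathcal F_j$ is empty, and $D_j=0$. We claim that, for $j\ge0$,
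\begin{equation}\label{eq:rec}
D_j\le4D_{j-1}+8D_{j-3}+16\Lambda^6\delta_j^2\,|G_{\delta_j}| .
\end{equation}

Write $\delta=\delta_j$, and take $I=[s_0,s_1]\in\mathcal F_j$. Let $e$ be the direction of $X_{s_1}-X_{s_0}$, and set $y(s):=e\cdot X_s-(1+\delta^2)s$. Then $y(s_1)-y(s_0)\ge L(I)/2$. The lead gained on any subinterval is at least the increment of $y$ on it. Let $I':=I\cap[s_1-M\delta^{-3},s_1]$.

\emph{Case 1: $y(s_1)-y(s)\ge L(I)/4$ for some $s\in I'$.} Then $L([s,s_1])\ge L(I)/4$, and the choice of $B$ shows that $[s,s_1]\in\mathcal F_{j-1}$.

\emph{Case 2: otherwise.} Then $y>y(s_0)+L(I)/4$ on $I'$. Let $N:=\lfloor\delta L(I)/4\rfloor\ge\delta L(I)/8$. We argue as in the rising sun lemma. For $0\le i\le N$, let $u_i$ be the last time in $I$ at which $y=y(s_0)+i/\delta$. All these times precede $I'$. For $i<N$, let $I_i$ be the interval from $u_i$ to the first later time at which $y=y(u_i)+1/\delta$. The intervals $I_i$ do not overlap, and $L(I_i)\ge1/\delta$.

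If $u\in I_i$, then $u+M\delta^{-3}\le s_1$, and $y\ge y(u)-1/\delta$ on $[u,s_1]$. Hence $I_i\subset G_\delta$. If $|I_i|\le(2\Lambda^6\delta^3)^{-1}$, then $I_i\in\mathcal F_{j-3}$, because $\Lambda^3\ge B$. If not, then $1/\delta\le2\Lambda^6\delta^2|I_i|$. Therefore
\[
L(I)\le\frac{8N}\delta\le8\sum_{I_i\in\mathcal F_{j-3}}L(I_i)+16\Lambda^6\delta^2|G_\delta\cap I| .
\]
Summing the two cases over a non-overlapping family proves \eqref{eq:rec}.

Since $4\Lambda^{-2}+8\Lambda^{-6}<1$, Lemma \ref{lem:G} and induction give $D_j\lesssim\delta_j^{-4n-2-\ep}$. Every interval $I$ thus satisfies
\[
L(I)\le2\delta_j^2|I|+C\delta_j^{-4n-2-\ep}\qquad\text{for all }j\ge0 .
\]
Choosing $\delta_j\asymp(1+|I|)^{-1/(4n+4+\ep)}$ gives \eqref{eq:landau} with $\sigma=2/(4n+4+\ep)$. \qed

\section{Proof of Proposition \ref{prop:rigid}}\label{sec:rigid}

Let $\K$ be the set of all locally uniform limits $Y:\R\to\R^3$ of $X_{t_j+\cdot}-X_{t_j}$, with $t_j\to\infty$. This set is nonempty, compact, and invariant under the shifts $Y\mapsto Y(t+\cdot)-Y(t)$. Its elements are $\nu$-Lipschitz and obey \eqref{eq:landau}, for a fixed $\sigma\in(0,\frac12)$. We must show that $\K$ contains a linear function $sv$. The bound $|v|\le1$ then follows from \eqref{eq:landau}.

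\subsection{Limit trajectories do not radiate}

The right side of \eqref{eq:J} tends to zero as $u\to\infty$. To see this, approximate $J\psi$ in $L^1$ by test functions and use Lemma \ref{lem:disp}. By dominated convergence,
\begin{equation}\label{eq:NR}
\int_\R I[\psi](s,Y(s))\,ds=0\qquad\text{for all }Y\in\K,\ \psi\in C_c^\infty(U).
\end{equation}

\begin{lemma}\label{lem:axis}
Let $Y\in\K$. In any orthonormal frame, put $y:=Y_3$ and $Z:=Y_1+iY_2$. If $\chi\in C_c^\infty(\R)$ and $\xi e_3\in U$ for all $\xi\in\operatorname{supp}\chi$, then
\begin{equation}\label{eq:axis}
\int_\R Z(s)^m\int e^{i(\lambda(\xi)s-\xi y(s))}\chi(\xi)\,d\xi\,ds=0\qquad(m=0,1,2,\dots).
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\chi$ is supported in $(0,\infty)$. For small $k_\perp=(k_1,k_2)$, consider
\[
\int_\R\int e^{i(\om(k_\perp,\xi)s-k_\perp\cdot Y_\perp(s)-\xi y(s))}\chi(\xi)\,d\xi\,ds .
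\]
On the support of $\chi$, the derivative $\partial_\xi\om$ is bounded below by a constant larger than $1$. On the other hand, $\limsup_{|s|\to\infty}|y(s)/s|\le1$. So the inner integral and its $k_\perp$-derivatives decay faster than any power of $s$. The expression is therefore smooth in $k_\perp$, and it vanishes identically by \eqref{eq:NR}.

Apply $(\partial_{k_1}+i\partial_{k_2})^m$ at $k_\perp=0$. The function $\om$ depends on $k_\perp$ only through $|k_\perp|^2$. Hence any derivative falling on $e^{i\om s}$ produces a factor $k_1+ik_2$, which is annihilated by $\partial_{k_1}+i\partial_{k_2}$ and vanishes at zero. What remains is \eqref{eq:axis}.

The same argument works with $\bar Z$ in place of $Z$. Taking complex conjugates then gives \eqref{eq:axis} for $\chi$ supported in $(-\infty,0)$.
\end{proof}

\subsection{A trajectory with small deviations}

\begin{lemma}\label{lem:dev}
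There are $Y\in\K$, $v\in\R^3$ and $\gamma_0<1$ such that $|Y(s)-sv|\lesssim1+|s|^{\gamma_0}$.
\end{lemma}

\begin{proof}
\emph{Case 1: there is a unit vector $e$ such that, for every $T>0$, some $Y\in\K$ has $e\cdot Y(T)\ge T$.} For such a $Y$, put $d_t(s):=Y(t+s)-Y(t)$. The mean of $e\cdot d_t(s)$ over $t\in[0,T]$ equals $s\,e\cdot Y(T)/T+O(s^2/T)$. Also
\[
|d_t(s)-se|^2=\big(|d_t(s)|^2-s^2\big)+2s\big(s-e\cdot d_t(s)\big).
\]
By \eqref{eq:landau}, the mean of the left side is thus $O(|s|^{2-\sigma})$ for $1\le|s|\le\sqrt T$. So for some $t$,
\[
\int_{1\le|s|\le\sqrt T}|d_t(s)-se|^2\,|s|^{\frac\sigma2-3}ds\le C ,
\]
with $C$ independent of $T$. Letting $T\to\infty$, we find $Y\in\K$ with $\int_{|s|\ge1}|Y(s)-se|^2|s|^{\sigma/2-3}ds\le C$. As $Y$ is Lipschitz, this implies $|Y(s)-se|^3\lesssim|s|^{3-\sigma/2}$ for $|s|\ge1$.

\emph{Case 2: otherwise.} Fix any $Y\in\K$ and any unit vector $e$, and put $y:=e\cdot Y$ and $u(s):=s-y(s)$. It suffices to show that $u$ is linear up to an error $O(1+|s|^{1/3})$. For some $T$, the maximum of $e\cdot\tilde Y(T)$ over $\tilde Y\in\K$ is less than $T$. By shift invariance there is then a $c_1>0$ with
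\begin{equation}\label{eq:mono}
u(s')-u(s)\ge c_1(s'-s)-C\qquad(s\le s').
\end{equation}
Choose $h$ with $\hat h\in C_c^\infty(\R)$ and $\hat h=1$ near $0$, and put $\chi:=\hat h-\hat h(2\,\cdot)$. Define
\[
p_R(z):=\frac1R\int h\Big(\frac{u(s)-z}R\Big)ds .
\]
Given $z$, pick $t$ with $u(t)=z$, and write $\eta=y(t+\tau)-y(t)$. For large $R$, we subtract \eqref{eq:axis} with $m=0$, applied to the shifted trajectory, and obtain
\[
p_R(z)-p_{2R}(z)=\frac1{2\pi}\int\!\!\int e^{i\xi(\tau-\eta)}\big(1-e^{i(\lambda(\xi)-\xi)\tau}\big)\chi(R\xi)\,d\xi\,d\tau .
\]
Write the bracket as $-i(\lambda-\xi)\tau\int_0^1e^{i\alpha(\lambda-\xi)\tau}d\alpha$. By \eqref{eq:mono} and $\lambda'\ge1$, the $\xi$-derivative of the total phase has modulus at least $c_1|\tau|-C$. Integrating by parts, we find that the $\xi$-integral is $O(R^{-4}|\tau|(1+|\tau|/R)^{-3})$. Hence $p_R-p_{2R}=O(R^{-2})$, uniformly in $z$.

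By \eqref{eq:mono} we also have $|p_R'|\lesssim1/R$. So $p_R=p+O(R^{-2})$ for dyadic $R$, with a constant $p$. Finally, \eqref{eq:mono} gives $\int_0^{u(s)}p_R(z)\,dz=s+O(R)$. Thus
\[
p\,u(s)=s+O(R+|s|R^{-2}).
\]
Taking $R\asymp|s|^{1/3}$ shows that $p\neq0$ and that $u(s)=s/p+O(|s|^{1/3})$ for large $|s|$.
\end{proof}

\subsection{Reduction to motion on a line}

The next lemma uses (B). It is proven in Appendix \ref{app:mean}.

\begin{lemma}\label{lem:mean}
For each $\gamma\in(0,1)$ there is a continuous function $\mathcal R$ on $\{\tau\ne0,\ |\eta|\le\nu|\tau|\}$ with
\[
|\mathcal R(\tau,\eta)|\lesssim|\tau|^{-1/2}e^{-c_1|\tau|^\gamma}\qquad\text{for some }c_1>0,
\]
such that, for $y$ and $Z$ as in Lemma \ref{lem:axis} and for $g=Z^m$,
\begin{equation}\label{eq:mean}
g(t)=\int_\R\mathcal R(s-t,y(s)-y(t))\,g(s)\,ds\qquad(t\in\R).
\end{equation}
\end{lemma}

Take $Y$ from Lemma \ref{lem:dev}, and choose the frame so that $v\in\R e_3$. Then $|Z(s)|\lesssim1+|s|^{\gamma_0}$. Fix $\gamma_0<\gamma_1<\gamma<1$. Summing the exponential series shows that \eqref{eq:mean} holds for $g=e^{zZ}$, for every $z\in\mathbb C$.

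For $N\in\mathbb N$, let $s_N$ maximize $N\Re Z(s)-|s|^{\gamma_1}$, and put
\[
\zeta_N(s):=N\big(Z(s_N+s)-Z(s_N)\big).
\]
Then $\Re\zeta_N(s)\le|s|^{\gamma_1}$. The functions $e^{\alpha\zeta_N}$, $0<\alpha\le1$, are therefore bounded by $e^{|s|^{\gamma_1}}$. They satisfy \eqref{eq:mean}, with $y$ replaced by $y(s_N+\cdot)$.

The kernel in \eqref{eq:mean} is continuous off the diagonal and has an integrable majorant, uniformly over $\nu$-Lipschitz functions $y$. So these functions are equicontinuous on compact sets. That is, given $T$, there is a $\Delta>0$, independent of $N$ and $\alpha$, with
\[
|e^{\alpha\zeta_N(s')}-e^{\alpha\zeta_N(s)}|\le\tfrac1{10}\qquad\text{for }s,s'\in[-T,T],\ |s-s'|\le\Delta .
\]
For given $s$, choose $\alpha=(1+|\zeta_N(s)|)^{-1}$. Then $|e^{\alpha(\zeta_N(s')-\zeta_N(s))}-1|\le\frac12$. By continuity in $s'$, this implies $\alpha|\zeta_N(s')-\zeta_N(s)|\le1$. Hence
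\[
1+|\zeta_N(s')|\le2\,(1+|\zeta_N(s)|).
\]
Since $\zeta_N(0)=0$, the functions $\zeta_N$ are bounded on $[-T,T]$, uniformly in $N$. Thus $Z(s_N+\cdot)-Z(s_N)\to0$ locally uniformly. By compactness, $\K$ contains a trajectory of the form $y(s)e_3$.

\subsection{Motion on a line is uniform}

For this trajectory, apply \eqref{eq:NR} with
\[
\psi(k)=\chi_1(\om(k))\,\chi_2(k_3)\,\lambda'(|k|)/|k| .
\]
Here $\chi_2\in C_c^\infty(-2,2)$ and $\chi_1\in C_c^\infty(\om_0,\infty)$. By (B), the support of $\psi$ lies in $U$ if $\om_0$ is large. Using $\om$ and $k_3$ as coordinates, and varying $\chi_2$, we obtain
\[
\int_\R e^{\pm iy(s)}\Big(\int e^{izs}\chi_1(z)\,dz\Big)ds=0 .
\]
Together with their complex conjugates, these identities say that $e^{iy}$ and $e^{-iy}$ have Fourier transforms supported in $[-\om_0,\om_0]$. By the Paley--Wiener--Schwartz theorem, both extend to entire functions of exponential type. Their product is $1$, so they have no zeros. By Hadamard's theorem, $e^{iy(s)}$ is the exponential of a linear function. Hence $y$ is linear. \qed

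\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

\subsection{Statement (a)}

Suppose that such a solution exists. Here $F(P)$ is parallel to $P$. As in \eqref{eq:cons}, $P_t$ then tends to a unit vector $e$, and
\begin{equation}\label{eq:acc}
-e\cdot\dot P_t\asymp|\dot P_t|\asymp t^{-1-\frac1{2n+1}}\qquad\text{for large }t .
\end{equation}
If $n=\frac14$, put $\alpha:=\frac23$. Otherwise fix $\alpha\in(\frac23,1)$ with $\alpha\le\frac1{2n+1}$. Then $|P_t-e|\lesssim t^{-\alpha}$, and for $0\le\tau\le t$,
\[
d(t,\tau):=X_t-X_{t-\tau}-\tau P_t=-\int_0^\tau(\tau-s)\dot P_{t-s}\,ds=O(\tau^2t^{-1-\alpha}).
\]
On the convex hull of $\tau e$, $\tau P_t$ and $X_t-X_{t-\tau}$, \eqref{eq:Gamma} gives $|\nabla^j\Gamma|\lesssim(1+\tau)^{-(4n+7+j)/3}$. Since $f=0$, Eq.\ \eqref{eq:eff} reads
\begin{equation}\label{eq:cmp}
\int_0^t\big[\Gamma(\tau,\tau P_t+d)-\Gamma(\tau,\tau P_t)\big]d\tau=\int_t^\infty\Gamma(\tau,\tau P_t)\,d\tau+O(t^{-1-\alpha}).
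\end{equation}
Below, $\Omega:=\Omega_e$.

\emph{The case $n<\frac14$.} Put $p:=\frac{4n+4}3\in[\frac43,\frac53)$. The left side of \eqref{eq:cmp} is $O(t^{-p-\alpha+2/3})$. On the right side we replace $P_t$ by $e$. For $\tau\le t^{3\alpha/2}$, the bound on $\nabla\Gamma$ shows that this costs $O(t^{-p-\alpha+2/3})$. The range $\tau>t^{3\alpha/2}$ contributes $O(t^{-3\alpha p/2})$, by \eqref{eq:Gamma}. As $F(e)=0$, we conclude that
\[
E(t):=\int_t^\infty e\cdot\Gamma(\tau,\tau e)\,d\tau=-2\int(e\cdot k)\,w\,\frac{\sin t\Omega}\Omega\,dk=O(t^{-p-\eta})
\]
for some small $\eta>0$. Consequently, as $\ep\downarrow0$,
\[
2\int\frac{(e\cdot k)\,w\,\ep^2}{\Omega^2(\ep^2+\Omega^2)}\,dk=\int_0^\infty(e^{-\ep t}-1)E(t)\,dt=O(\ep^{p-1+\eta}).
\]
The half-space $e\cdot k<0$ contributes $O(\ep^2)$ to the left side, and elsewhere the integrand is nonnegative. The region $|k|\asymp\ep^{1/3}$, $\theta\le\ep^{1/3}$ has volume $\asymp\ep^{5/3}$, and $\Omega\asymp\ep$ there. It contributes $\asymp\ep^{p-1}$, which is a contradiction.

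\emph{The case $n=\frac14$.} The right side of \eqref{eq:cmp} is $O(t^{-5/3})$. Let
\[
\Gamma_1(\tau):=\nabla_x\Gamma(\tau,\tau e)=2\int k\otimes k\,w\sin(\tau\Omega)\,dk=O((1+\tau)^{-3}).
\]
For $t\in[T,2T]$, the bound on $\nabla^2\Gamma$ reduces \eqref{eq:cmp} to
\[
\int_0^{T/2}\Gamma_1(\tau)\,d(t,\tau)\,d\tau=O(T^{-5/3}).
\]
For $\tau\le T/2$ we have $\int_T^{2T}d(t,\tau)\,dt=-\frac12\tau^2(P_{2T}-P_T)+O(\tau^3T^{-5/3})$. Integrating in $t$ therefore gives
\begin{equation}\label{eq:mass}
\Big(\int_0^{T/2}\tau^2\Gamma_1(\tau)\,d\tau\Big)(P_{2T}-P_T)=O(T^{-2/3}).
\end{equation}
Up to $O(1)$, the matrix in \eqref{eq:mass} equals
\[
\int_0^\infty e^{-\tau/T}\tau^2\Gamma_1(\tau)\,d\tau=4\int k\otimes k\,w\,\Im(T^{-1}-i\Omega)^{-3}dk .
\]
From $\Omega\asymp|k|(|k|^2+\theta^2)$ we get $\int_{\Omega<s}|k|^2w\,dk\asymp s^3$ for small $s$, and $\int\theta|k|^2w\,\Omega^{-3}dk<\infty$. So the matrix equals $-m_T\,e\otimes e+O(1)$, where
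\[
m_T:=4\int_{\Omega>1/T}|k|^2w\,\Omega^{-3}dk\asymp\log T .
\]
By \eqref{eq:acc}, $|e\cdot(P_{2T}-P_T)|\asymp|P_{2T}-P_T|\asymp T^{-2/3}$. This contradicts \eqref{eq:mass}. \qed

\subsection{Statement (b)}

Let $\hat V(k):=e^{-\Lambda|k|^2}\sin(\pi\om)/(\pi\om)$, with $\Lambda$ large. This function is entire, because $\om^2$ is a polynomial, and it has Gaussian decay in strips around $\R^3$. So $V$ decays exponentially. The real zeros of $\hat V$ are the spheres $\om=1,2,\dots$

Take $X_t:=R(\cos t,\sin t,0)$ and expand $e^{-ik\cdot X_t}=\sum_j\gamma_j(k)e^{-ijt}$. Then
\[
a_t:=-c\sum_{j\in\mathbb Z}\frac{\gamma_je^{-ijt}}{\om-j}
\]
solves the first equation in \eqref{eq:a}. It has finite energy, since $|\sin\pi\om|\le\pi|\om-j|$ and $\sum|\gamma_j|\lesssim1+R|k|$.

This field is even in $k_3$ and rotates rigidly with the particle. The field energy and the interaction energy are therefore constant, and the force does no work. Hence the force equals $\rho\,\phi(R)X_t$, for a scalar $\phi(R)$ independent of $\rho$. Expanding to first order in $R$, we have
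\[
a_t=-\frac c\om+c\,\frac{i\om\,k\cdot X_t-k\cdot\dot X_t}{\om^2-1}+O(R^2),
\]
and so
\[
\phi(R)=\int\frac{(k_1^2+k_2^2)\,w}{\om(\om^2-1)}\,dk+O(R).
\]
For large $\Lambda$ the region $\om<1$ dominates, and the integral is negative. Choose $R$ small and $\rho:=-1/\phi(R)$. Then the force equals $-X_t=\ddot X_t$. \qed

\appendix

\section{Proof of Lemma \ref{lem:disp}}\label{app:disp}

We use non-stationary phase and van der Corput's lemma, as in \cite[Ch.~VIII]{St}. Let $t>0$ and $\kappa\le1$. If $\kappa t\le1$, the bound \eqref{eq:dyadic} is trivial. If $|x|\le t/2$, then $|\nabla\om|\ge1$ gives the bound $\kappa^3(1+\kappa t)^{-N}$.

In the remaining case, stationary phase on the unit sphere yields
\[
I[m](t,x)=\sum_\pm\int_{\kappa/2}^{2\kappa}e^{i(\lambda(r)t\mp r|x|)}m_\pm(r)\,dr,\qquad|\partial_r^jm_\pm|\lesssim\kappa^{2-j}(\kappa t)^{-1}.
\]
Since $\lambda''(r)\asymp\min(r,1)$, van der Corput's lemma gives \eqref{eq:dyadic}.

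We also have $\lambda'(r)-1\gtrsim\min(r,1)^2$. So there is a $c_0>0$ such that, if $|x|\le(1+c_0\min(\kappa,1)^2)t$, both phases have derivatives of size $\gtrsim\kappa^2t$. Integration by parts then replaces the exponent $\frac12$ in \eqref{eq:dyadic} by any $N$. For $\kappa>1$ the same arguments lose only powers of $\kappa$.

For (b), let $t\ge1$ and decompose $m$ dyadically. The scales $\kappa\le t^{-1/3}$, together with the scales with $c_0\min(\kappa,1)^2\ge q$, contribute $O(t^{-(\ell+5)/3})$. Each remaining scale contributes $O(t^{-3/2}\kappa^{\ell+1/2}(1+\kappa)^{-N})$. These terms add up to the second term in \eqref{eq:symbol}. \qed

\section{Proof of Lemma \ref{lem:wave}}\label{app:wave}

Write $t=s-u$ and $x=X_s-X_u$, so that $|x|\le\nu|t|$. We call a term \emph{harmless} if its integral over $t$ is bounded independently of $M$, $\delta$ and $u$. There are four regions.

\emph{(i) $|t|\ge\mu^{-3}$.} By \eqref{eq:dyadic} and \eqref{eq:psi}, $|\varphi|\lesssim|t|^{-1}(\mu^3|t|)^{-1/3}$. This is harmless.

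\emph{(ii) $|x|<|t|/2$.} If $r/t\ge-\frac12$, then $|r+\lambda'(\xi)t|\gtrsim|r|+\lambda'(\xi)|t|$. Two integrations by parts give
\begin{equation}\label{eq:nonstat}
|\partial_rb_t(r)|\lesssim\sum_{\kappa\in\{\delta,\mu\}}\kappa\,(1+\kappa|t|+\kappa|r|)^{-2}.
\end{equation}
As $|\varphi|\le2\sup_{|r|\le|x|}|\partial_rb_t(r)|$, this region is harmless.

\emph{(iii) $|x|\ge|t|/2$ and $|t|\le\delta^{-3}$.} From $|\lambda(\xi)-\xi|\le|\xi|^3$ we get $b_t(r)=b(r+t)+O(\delta^3|t|)$. Hence
\[
\varphi=\frac{b(t+|x|)-b(t-|x|)}{|x|}+O(\delta^3),
\]
and the error is harmless. We have $t-|x|\le1/\delta$: this is trivial for $t\le0$, and follows from $u\in G_\delta$ for $t>0$. So $b(t-|x|)=0$, and the main term is nonnegative.

The times $2/\delta\le t\le((1+\nu)\mu)^{-1}$ belong to region (iii), and for them $b(t+|x|)=1$. They contribute at least $\int dt/(\nu t)\ge(3\nu)^{-1}\log M-C$.

\emph{(iv) $|x|\ge|t|/2$ and $\delta^{-3}\le|t|\le\mu^{-3}$.} Integrating \eqref{eq:nonstat} shows that $|b_t(r)|\lesssim(\mu|t|)^{-1}$ when $r/t\ge0$. Since $\delta^3\le\mu$, the corresponding term of $\varphi$ is harmless. It remains to bound $b_t(|x|)$ from below for $t<0$, and $b_t(-|x|)$ from above for $t>0$.

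Replacing $\lambda(\xi)$ by $\xi+\xi^3/2$ changes $b_t(r)$ by $O(|t|^{-1/8})$, uniformly in $r$, which is harmless. Indeed, for $|\xi|\lesssim|t|^{-1/4}$ the phases differ by $O(|\xi|^5|t|)$, and $|\hat b|\lesssim1/|\xi|$. On each higher dyadic scale $\kappa$, van der Corput's lemma bounds both integrals by $C\kappa^{-1}(\min(\kappa,1)|t|)^{-1/2}$.

We now use the integrated Airy function $\mathsf A(z):=\int_{-\infty}^z\Ai(-z')\,dz'$. It satisfies
\[
\mathsf A\ge0,\qquad\mathsf A(z)=\mathbf 1_{z>0}+O\big((1+|z|)^{-3/4}\big).
\]
The second property is the classical asymptotics. The first follows from Sturm's comparison theorem: each arch of $|\Ai(-z)|$, reflected in its left endpoint, lies under the preceding arch, and the first arch of $\Ai(-z)$ is positive.

Put $d:=|x|-|t|$ and $h:=(3|t|/2)^{1/3}$. For $t>0$, the modified $b_t(-|x|)$ equals
\[
-\int b'(z)\,\mathsf A\Big(\frac{d+z}h\Big)dz .
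\]
On the support of $b'$ we have $d+z\ge\delta^2t$, because $u\in G_\delta$ and $t\le M\delta^{-3}$. Since $\int b'=0$ and $\int|b'|\le2$, this expression is $O((\delta^3t)^{-1/2})$. After division by $|x|$ it is harmless.

For $t<0$, the modified $b_t(|x|)$ equals
\[
\int\delta\vartheta'(\delta z)\,\mathsf A\Big(\frac{d-z}h\Big)dz-\int\mu\vartheta'(\mu z)\,\mathsf A\Big(\frac{d-z}h\Big)dz .
\]
The second integral is $\vartheta(\mu d)+O((\mu h)^{3/4})$. The first is nonnegative. If $\vartheta(\mu d)\ne0$, then $d-z\ge1/(2\mu)$ on the support of the first integrand, and the first integral is $1+O((\mu h)^{3/4})$. In all cases the difference is at least $-C(\mu^3|t|)^{1/4}$. After division by $|x|$, this lower bound is harmless too. \qed

\section{Proof of Lemma \ref{lem:mean}}\label{app:mean}

Choose an integer $p\ge3$ with $p/(p+1)\ge\gamma$. Let $\xi_0$ be so large that $\hat V(k)\ne0$ for $|k|\ge\xi_0$, and $\lambda'\ge2\nu$ on $[\xi_0,\infty)$. Put $\chi_0(\xi):=\exp(-(\xi-\xi_0)^{-p})$ for $\xi>\xi_0$.

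By non-stationary phase and approximation, \eqref{eq:axis} extends to Schwartz functions $\chi$ supported in $|\xi|\ge\xi_0$. For $0<\ep\le1$ and $|\eta|\le\nu|\tau|$, set
\[
E(\xi):=e^{(i\tau-\ep)\lambda(\xi)-i\xi\eta},\qquad \mathcal R_\ep(\tau,\eta):=\Re\int_{\xi_0}^\infty\chi_0\lambda'E\,d\xi .
\]
Using both signs of $\xi$ in \eqref{eq:axis}, we obtain, for $g=Z^m$,
\begin{equation}\label{eq:Reps}
\int\mathcal R_\ep(s-t,y(s)-y(t))\,g(s)\,ds=0 .
\end{equation}
An integration by parts gives
\[
\mathcal R_\ep=\Re\frac{F_1-i\eta F_0}{\ep-i\tau},\qquad F_0:=\int_{\xi_0}^\infty\chi_0E\,d\xi,\quad F_1:=\int_{\xi_0}^\infty\chi_0'E\,d\xi .
\]
Since $\int\chi_0'=1$ and $\int\chi_0'\lambda<\infty$, we have $|F_1-1|\lesssim|\tau|+\ep$.

Next, rotate the contour to the ray $\xi=\xi_0+re^{\pm i\pi/(4p)}$, where $\pm$ is the sign of $\tau$. In the sector swept out, $\Re\lambda>0$ and $\Im(\lambda(\xi)-\xi^2)=O(|\Im\xi|)$. So if $\xi_0$ is large enough, then $|E|\le\exp(-|\tau|\,|\Im\xi|\Re\xi)$ there. On the ray, for some $c_2>0$,
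\[
|\chi_0E|\le\exp\big(-c_2r^{-p}-c_2|\tau|(r+r^2)\big).
\]
As $r^{-p}+|\tau|r\ge|\tau|^{p/(p+1)}$, it follows that, uniformly in $\ep$,
\[
|F_0|\lesssim|\tau|^{-1/2}e^{-c_1|\tau|^\gamma},\qquad|F_1|\lesssim e^{-c_1|\tau|^\gamma}.
\]
The rotated integrals converge as $\ep\downarrow0$ to continuous functions of $(\tau,\eta)$, for $\tau\ne0$. Hence so does $\mathcal R_\ep$, and we call its limit $-\pi\mathcal R$.

The bounds above show that $\mathcal R_\ep=\ep/(\ep^2+\tau^2)+O(|\tau|^{-1/2})$ for $|\tau|\le1$, and that $|\mathcal R_\ep|\lesssim|\tau|^{-1/2}e^{-c_1|\tau|^\gamma}$ for $|\tau|\ge1$. The Poisson kernel $\ep/(\ep^2+\tau^2)$ tends to $\pi\delta(\tau)$. Letting $\ep\downarrow0$ in \eqref{eq:Reps} therefore gives \eqref{eq:mean}. \qed

\end{document}
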